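# Optimal convergence rate and bootstrap level error of kernel-based independence and mean independence tests for weakly dependent data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the null distribution of the empirical Hilbert–Schmidt independence criterion lies within $O(1/n)$ of its limit in Kolmogorov distance when the data are near epoch dependent on an i.i.d. sequence. The rate is optimal and requires no Cramér condition. It holds for every smooth, first-order degenerate function of a Hilbert space valued mean, provided that enough moments exist, the dependence decays at a high enough polynomial rate and the limit has enough nonzero eigenvalues. This extends the $O(1/n)$ rate of Bentkus and Götze to dependent data and to non-quadratic statistics. We then compute the two leading terms of the level error of the dependent wild bootstrap, and give a data-driven bandwidth that asymptotically minimizes this error.

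## 1. Introduction

The Hilbert–Schmidt independence criterion (HSIC) of Gretton et al. (2007) contains, for suitable kernels, the distance covariance (Székely et al., 2007) and the martingale difference divergence (Shao and Zhang, 2014). For time series, its null limit depends on a long-run covariance operator. It is therefore usually calibrated with the dependent wild bootstrap (Shao, 2010; Leucht and Neumann, 2013; Chwialkowski et al., 2014).

Diz-Castro, Febrero-Bande and González-Manteiga (2026) established the limit law and the consistency of this bootstrap for near epoch dependent data in Polish spaces. In their simulations the level depends strongly on the bootstrap bandwidth, and independence tests are more conservative than mean independence tests. They leave the choice of bandwidth as an open problem. Ghoshal and Shao (2026) avoid that choice by sample splitting and self-normalization, which changes the statistic. To choose a bandwidth for the HSIC itself, one has to know how accurate the approximations are.

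For i.i.d. data and exactly quadratic statistics, the accuracy of the limit law is well understood. Esseen (1945) obtained the rate $n^{-d/(d+1)}$ in dimension $d$, and Götze (1979) obtained $n^{-1+\epsilon}$ for von Mises functionals. Bentkus and Götze (1997, 1999) reached the optimal rate $1/n$; see also Götze and Zaitsev (2014). The HSIC is not quadratic, because it is centred at sample means. For non-quadratic statistics of possibly discrete data, the bounds known to us lose a power of $n$, even for the multinomial likelihood ratio (Ulyanov and Zubov, 2009; Puchkin and Ulyanov, 2023).

Under dependence, the best bounds we know for Hilbert space norms are those of Jirak (2018). They allow shifted balls and are of order $n^{-1/2}$ for linear processes and $(\log n/n)^{1/2}$ for geometrically dependent nonlinear ones. Expansions of rejection probabilities are available in finite dimension, under Gaussianity (Velasco and Robinson, 2001; Sun et al., 2008) or a conditional Cramér condition (Götze and Hipp, 1983; Götze and Künsch, 1996).

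Section 2 writes the HSIC as a smooth function of a mean. Section 3 gives the rate $1/n$ for all such statistics, the level error of the wild bootstrap and the resulting bandwidth. Section 4 discusses the scope of the results, and the Appendix contains the proofs.

The proofs use Götze's symmetrization and the multiplicative inequality of Bentkus and Götze. Conditioning to create independent summands goes back to Götze and Hipp (1983) and Jirak (2016). The new step is a conditioning argument on two scales. A set of $n^{0.6}$ summands locates the few frequencies at which the characteristic function can be large, and a much smaller set bounds their total contribution. This step tolerates polynomial losses, which lets it absorb both the dependence and the non-quadratic terms.

## 2. Kernel statistics as smooth functions of a mean

### 2.1. General framework

Let $\{\eta_t\}_{t\in\mathbb Z}$ be i.i.d. with values in a Polish space, and let $W_t=\Pi(\{\eta_{t+j}\}_{j\in\mathbb Z})$ take values in a separable Hilbert space $\mathcal H$. We study $n\Psi(\bar W)$, where $\bar W=n^{-1}\sum_{t=1}^nW_t$ and $\Psi:\mathcal H\to\mathbb R$ is measurable. The conditions involve an integer $r$.

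**(C1)** $\mathbb EW_0=0$, $\mathbb E\|W_0\|^r<\infty$ and $\mathbb E\|W_0-\mathbb E[W_0\mid\eta_{-j},\dots,\eta_j]\|=O(j^{-r})$.

Let $\Sigma=\sum_{k\in\mathbb Z}\mathbb E[W_0\otimes W_k]$ and $G\sim N(0,\Sigma)$.

**(C2)** $\Psi$ has five bounded continuous derivatives near $0$, with $\Psi(0)=0$ and $D\Psi(0)=0$. Writing $Q(w)=\frac12D^2\Psi(0)[w,w]=\langle Bw,w\rangle$ with $B$ self-adjoint, the operator $\Sigma^{1/2}B\Sigma^{1/2}$ has rank at least $r$.

The form $Q$ may be indefinite. We denote by $F$, $f$ and $\psi$ the distribution function, density and characteristic function of $Q(G)$.

### 2.2. Independence and mean independence

Let $(X_t,Y_t)$ be stationary, and let $U_t$ and $V_t$ be the images of $X_t$ and $Y_t$ under the feature maps of two kernels, centred at their expectations. Put $Z_t=U_t\otimes V_t$.

If both kernels are characteristic, $\mathbb EZ_0=0$ is equivalent to the independence of $X_0$ and $Y_0$. If the first is characteristic and the second is linear, it is equivalent to $\mathbb E[Y_0\mid X_0]=\mathbb EY_0$ (Diz-Castro et al., 2026, Propositions 2 and 3). Neither null hypothesis excludes dependence between $X_s$ and $Y_t$ for $s\ne t$.

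The usual test statistic is

$$
n\,\mathrm{HSIC}_n=n\Psi(\bar W),\qquad W_t=(Z_t,U_t,V_t),\qquad \Psi(z,u,v)=\|z-u\otimes v\|^2. \tag{1}
$$

Let $\Gamma_k=\mathbb E[Z_0\otimes Z_k]$ and $\Gamma=\sum_k\Gamma_k$. Let $\{e_j\}$ be an orthonormal basis of eigenvectors of $\Gamma$, with eigenvalues $\lambda_j$. Then $F$ is the distribution function of $\sum_j\lambda_jg_j^2$, where the $g_j$ are i.i.d. standard normal.

In this setting (C1) includes the null hypothesis, and (C2) says that $\Gamma$ has rank at least $r$. For example, for an i.i.d. sample of independent $X$ and $Y$, the rank is infinite if the first kernel is characteristic, $X$ has infinite support and $V_0$ is not a.s. zero.

## 3. Accuracy of kernel-based tests

### 3.1. Rate of convergence to the limit distribution

**Theorem 1.** *There is an absolute constant $r$ such that (C1) and (C2) imply*

$$
\sup_{x\in\mathbb R}\big|\mathbb P(n\Psi(\bar W)\le x)-F(x)\big|\le \frac Cn ,
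$$

*where $C$ does not depend on $n$. In particular, this holds for $n\,\mathrm{HSIC}_n$.*

The rate cannot be improved.

**Example 1.** Let the $X_t$ be fair signs and the $Y_t$ be Wiener processes in $L^2(0,1)$, all independent. Use linear kernels; the one on $\{-1,1\}$ is characteristic. Given the signs, $n\,\mathrm{HSIC}_n$ is distributed as $(1-\bar X^2)\|Y_0\|^2$. Hence, for $x>0$,

$$
\mathbb P(n\,\mathrm{HSIC}_n\le x)=F(x)+xf(x)/n+o(1/n).
$$

Some rank condition is also necessary: for fair signs $W_t$, the variable $n\bar W^2$ has atoms of order $n^{-1/2}$.

**Remark 1.** Theorem 1 also covers the maximum mean discrepancy and the HSIC of several variables. It gives the rate $1/n$ for the likelihood ratio and the other power divergence statistics of a multinomial sample with more than $r$ cells of positive probability. To our knowledge, this case and that of the HSIC are new even for i.i.d. data.

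### 3.2. Level error of the wild bootstrap

Let $\hat Z_t=(U_t-\bar U)\otimes(V_t-\bar V)$ and $\check Z_t=\hat Z_t-n^{-1}\sum_s\hat Z_s$. The bootstrap statistic of Diz-Castro et al. (2026) is $\|n^{-1/2}\sum_t\xi_t\check Z_t\|^2$. The multipliers $\xi_t$ are jointly Gaussian with mean zero and variance one, independent of the data, and have correlations $\rho_n(s-t)$.

Let $Q_n^*$ be the conditional $(1-\alpha)$ quantile of this statistic, for a fixed $\alpha\in(0,1)$. We make the following assumption on the multipliers and the bandwidth $\ell=\ell_n$.

**(C3)** $n^{1/6}\le\ell\le n^{1/2}$, $\rho_n(k)=0$ for $|k|\ge\ell$, and $1-\rho_n(k)\le Ck^2/\ell^2$. Moreover,

$$
\ell^2(1-\rho_n(k))\to c_0k^2\ \text{ for each }k,\qquad \frac1\ell\sum_{k\in\mathbb Z}\rho_n(k)\to c_1,\qquad \frac1\ell\sum_{k\in\mathbb Z}\rho_n(k)^2\to c_2 .
$$

The triangular moving average multipliers recommended in that paper have $(c_0,c_1,c_2)=(6,\,3/4,\,151/280)$, as does the Parzen window.

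Let $q=F^{-1}(1-\alpha)$ and $\Gamma^{(2)}=\sum_kk^2\Gamma_k$. Let $f_j$ be the density of $Q(G)+\lambda_j\chi^2_2$, with independent summands. With all densities and their derivatives evaluated at $q$, define

$$
\kappa_1=c_0\sum_j\langle\Gamma^{(2)}e_j,e_j\rangle f_j,\qquad
\kappa_2=c_1qf+c_2\Big(2qf+q^2f'-\frac2f\sum_j\lambda_j^2f_jf_j'\Big). \tag{2}
$$

**Theorem 2.** *There is an absolute constant $r$ such that, in the setting (1), conditions (C1)–(C3) imply*

$$
\mathbb P(n\,\mathrm{HSIC}_n>Q_n^*)=\alpha+\frac{\kappa_1}{\ell^2}+\kappa_2\frac\ell n+o\Big(\frac1{\ell^2}+\frac\ell n\Big).
$$

For a single nonzero eigenvalue, (2) formally reduces to $\kappa_2=c_1qf-c_2q^2f'>0$. This is the coefficient found by Sun et al. (2008) in the Gaussian location model, where long bandwidths cause over-rejection. When the spectrum is spread out, the sign is reversed.

**Proposition 1.** *Let $\alpha<1/2$, let $\varphi$ be the standard normal density and let $z_\alpha$ be its upper $\alpha$ quantile. As $\max_j\lambda_j^2/\sum_j\lambda_j^2\to0$,*

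$$
\kappa_2\sim-\frac{c_2}{2}\,z_\alpha\varphi(z_\alpha)\,\frac{(\sum_j\lambda_j)^2}{\sum_j\lambda_j^2}.
$$

Long bandwidths then make the test conservative, in proportion to the effective rank of $\Gamma$. This suggests an explanation for the simulations of Diz-Castro et al. (2026), since replacing a linear kernel by a characteristic one tends to spread the spectrum. For Gaussian kernels, i.i.d. data and $n=1000$, they report levels $0.048$, $0.035$ and $0.019$ at $\ell=8$, $20$ and $40$, a nearly linear decrease.

### 3.3. Bandwidth selection

Suppose that $\kappa_1\kappa_2\ne0$. Bandwidths of order $n^{1/5}$ then give a level error of exact order $n^{-2/5}$. The leading error in Theorem 2 is smallest in absolute value at

$$
\ell^*=\begin{cases}(2n\kappa_1/\kappa_2)^{1/3},&\kappa_1\kappa_2>0,\\ (-n\kappa_1/\kappa_2)^{1/3},&\kappa_1\kappa_2<0.\end{cases} \tag{3}
$$

Let $\hat\Gamma_k$ be the sample autocovariance operators of $\check Z_t$. Estimate $\Gamma$ and $\Gamma^{(2)}$ by summing $\hat\Gamma_k$ and $k^2\hat\Gamma_k$ over $|k|\le n^{1/40}$. Substituting these estimates in (2) and (3) defines $\hat\ell$. Negative estimated eigenvalues are allowed, and we put $\hat\ell=1$ if the result is undefined.

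**Theorem 3.** *Assume (C1) and (C2) in the setting (1), with $r$ a sufficiently large absolute constant, and let $\kappa_1\kappa_2\neq0$. Use multipliers with correlations $\rho(k/\hat\ell)$, where $\rho$ is a $C^2$ correlation function vanishing outside $[-1,1]$. Then*

$$
n^{2/3}\,\big|\mathbb P(n\,\mathrm{HSIC}_n>Q_n^*)-\alpha\big|\longrightarrow
\begin{cases}3(|\kappa_1|\kappa_2^2/4)^{1/3},&\kappa_1\kappa_2>0,\\0,&\kappa_1\kappa_2<0.\end{cases}
$$

*For the same $\rho$, no deterministic bandwidth sequence in $[n^{1/6},n^{1/2}]$ gives a smaller lower limit.*

## 4. Discussion and further research

Under our conditions, serial dependence does not slow the convergence of the HSIC to its null limit. The dominant calibration error comes from estimating $\Gamma$, and the bandwidth that minimizes it has order $n^{1/3}$.

Our hypotheses are stronger than those needed for consistency. The constant $r$ produced by the proof is large, and we have not tried to optimize it. For i.i.d. quadratic forms, Bentkus and Götze (1997) need only four moments and nine eigenvalues.

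We also take the underlying sequence to be i.i.d., whereas Diz-Castro et al. (2026) allow it to be absolutely regular. Our framework includes linear processes and contracting nonlinear autoregressions, whether or not they are mixing. We do not know whether Theorem 1 holds for general absolutely regular sequences. Finally, the kernels are fixed, so the median heuristic is not covered.

## Appendix A. Proofs of results in Section 3

### A.1. Preliminary results

Throughout, $n$ is large, and $C,c>0$ depend neither on $n$ nor on the frequency variables. We fix a small absolute constant $\epsilon\in(0,0.02)$. The symbol $n^{O(\epsilon)}$ stands for a factor bounded in modulus by $Cn^{a\epsilon}$, where $a$ is absolute and does not depend on $\epsilon$.

For a random element $\xi$, the notation $\xi=O(y)$ means $\|\xi\|_p\le Cy$. Only finitely many orders $p$ are used, all absolute, and $r$ is chosen last, large in terms of them and of $\epsilon$. By Markov's inequality, $\xi=O(y)$ gives $\|\xi\|\le n^ay$ outside an event of probability $O(n^{-10})$, for each of the finitely many absolute exponents $a>0$ that we need.

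**Finite dependence.** The inequality $(\mathbb E\|\xi\|^p)^2\le\mathbb E\|\xi\|\,\mathbb E\|\xi\|^{2p-1}$ and (C1) give

$$
\|W_0-\mathbb E[W_0\mid\eta_{-j},\dots,\eta_j]\|_p\le C(1+j)^{-p}. \tag{A.1}
$$

Let $m=\lceil n^{\epsilon/4}\rceil$. From now on we replace $W_t$ by $\mathbb E[W_t\mid\eta_{t-m},\dots,\eta_{t+m}]$, keeping the original $\Sigma$ and $\Gamma$. The new sequence satisfies (A.1) uniformly in $n$ and differs from the old one by $O(n^{-10})$. The test statistic and the bootstrap covariance therefore change by at most $n^{-2}$ outside an event of probability $O(n^{-2})$. This is harmless, because all approximating distribution functions below are Lipschitz.

**Moments.** Let $\xi$ be a Hilbert space valued function of the innovations, and let $\xi^{(i)}$ result from resampling $\eta_i$. Burkholder's inequality gives $\|\xi-\mathbb E\xi\|_p^2\le C\sum_i\|\xi-\xi^{(i)}\|_p^2$. By (A.1), $\|W_t-W_t^{(i)}\|_p\le C(1+|t-i|)^{-p}$. Hence

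$$
\sum_ta_tW_t=O\Big(\big(\textstyle\sum_ta_t^2\big)^{1/2}\Big). \tag{A.2}
$$

Let $\Lambda$ be a bounded bilinear map into a Hilbert space, let $a(k)$ be bounded weights vanishing for $|k|\ge\ell$, where $\ell\geq m$, and let $J\subset[1,n]$ be an interval. By (A.2), resampling one innovation changes the sum below by $O(\sqrt\ell)$. The sum involves $O(|J|+\ell)$ innovations, so

$$
\sum_{s\in J}\sum_{t=1}^na(s-t)\{\Lambda(W_s,W_t)-\mathbb E\Lambda(W_s,W_t)\}=O\big(\sqrt{\ell(|J|+\ell)}\big). \tag{A.3}
$$

**Cumulants.** Joint cumulants of random vectors act on bounded multilinear forms through the usual moment formula, and we measure them in the dual norm. Suppose that the ordered times $t_1,\dots,t_k$, $k\le4$, have largest gap $g\ge1$. Approximating as in (A.1) with $j=\lfloor(g-1)/2\rfloor$ splits the variables into two independent groups. Thus $\|\mathrm{cum}(W_{t_1},\dots,W_{t_k})\|\le Cg^{-p}$, and these cumulants are summable when one time is fixed. For $S=\sqrt n\,\bar W$ we get

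$$
\mathrm{cum}_2(S)=\Sigma+O(n^{-1}),\qquad \mathrm{cum}_3(S)=O(n^{-1/2}),\qquad \mathrm{cum}_4(S)=O(n^{-1}). \tag{A.4}
$$

The next two lemmas follow the method of Tikhomirov (1980) and Barbour (1986). Write $|h|_j=\sup_z\|D^jh(z)\|/(1+\|z\|)^{30}$.

**Lemma 1.** *Let $\zeta=\zeta_1+\dots+\zeta_M$, where $\zeta_a=O(M^{-1/2})$ is a centred Hilbert space valued function of $\omega_{a-2},\dots,\omega_{a+2}$ and the $\omega_a$ are independent. For smooth $h$ and $k\le3$,*

$$
\mathbb E\langle\zeta,h(\zeta)\rangle=\sum_{j=1}^k\frac1{j!}\mathrm{cum}_{j+1}(\zeta)[\mathbb ED^jh(\zeta)]+O(M^{-k/2}|h|_{k+1}).
$$

*Proof.* Note that $\zeta=O(1)$. Let $\xi=O(\nu)$ be a random tensor, measured in the dual norm above, that depends on boundedly many of the $\omega_a$. We claim that, for $h$ with values in multilinear forms,

$$
\mathbb E[\xi\cdot h(\zeta)]=\sum_{j=0}^k\gamma_j\cdot\mathbb ED^jh(\zeta)+O(\nu M^{-(k+1)/2}|h|_{k+1}),
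$$

with tensors $\gamma_j$ that do not depend on $h$. For $k=-1$ this is Hölder's inequality.

For the induction step, let $\delta=O(M^{-1/2})$ be the sum of those $\zeta_a$ that share an $\omega$ with $\xi$. Then $\zeta-\delta$ is independent of $\xi$, so

$$
\mathbb E[\xi\cdot h(\zeta)]=\mathbb E\xi\cdot\mathbb Eh(\zeta)+\mathbb E[(\xi-\mathbb E\xi)\cdot(h(\zeta)-h(\zeta-\delta))].
$$

Expand $h(\zeta-\delta)$ around $\zeta$ to order $k$. For $1\le j\le k$, apply the claim of order $k-j$ to $(\xi-\mathbb E\xi)\otimes\delta^{\otimes j}$ and $D^jh$. This proves the claim.

Now take $\xi=\zeta_a$ and sum over $a$. For polynomials $h$ of degree at most $k$ the remainder vanishes, and the formula in the lemma is the exact moment–cumulant identity. Comparing the two on polynomials of increasing degree identifies the coefficients. ∎

**Lemma 2.** *With $|\phi|_*=\max_{1\le j\le12}|\phi|_j$,*

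$$
\mathbb E\phi(S)=\mathbb E\phi(G)+\tfrac16\mathrm{cum}_3(S)[\mathbb ED^3\phi(G)]+O\Big(\frac1n\sum_{j=2,4,6}\|\mathbb ED^j\phi(G)\|+\Big(\frac mn\Big)^{3/2}|\phi|_*\Big).
$$

*Proof.* Let $S_\tau=\sqrt\tau S+\sqrt{1-\tau}\,G$, with $G$ independent of $S$. Gaussian integration by parts and Lemma 1, with blocks of length $m$ and $k=3$, give

$$
\begin{aligned}
\frac{d}{d\tau}\mathbb E\phi(S_\tau)={}&\tfrac12(\mathrm{cum}_2(S)-\Sigma)[\mathbb ED^2\phi(S_\tau)]+\tfrac{\sqrt\tau}4\mathrm{cum}_3(S)[\mathbb ED^3\phi(S_\tau)]\\
&+\tfrac\tau{12}\mathrm{cum}_4(S)[\mathbb ED^4\phi(S_\tau)]+O((m/n)^{3/2}|\phi|_5).
\end{aligned}
$$

Apply this identity to directional derivatives of $\phi$ and use (A.4). First, $\mathbb ED^j\phi(S_\tau)=\mathbb ED^j\phi(G)+O(n^{-1/2}|\phi|_*)$ for $j\le6$. A second application then gives

$$
\mathbb ED^3\phi(S_\tau)=\mathbb ED^3\phi(G)+O(n^{-1/2}\|\mathbb ED^6\phi(G)\|+n^{-1}|\phi|_*).
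$$

Substitute these estimates and integrate over $\tau\in[0,1]$. ∎

We shall also use that, for a polynomial $P$ of bounded degree with bounded multilinear coefficients,

$$
|\mathbb EP(G)e^{\mathrm i\theta Q(G)}|\le C(1+|\theta|)^{-r/2}. \tag{A.5}
$$

To see this, write $G$ as a normalized sum of $k=\deg P+1$ independent copies. Each term in the multilinear expansion of $P$ omits one copy. Integrating over that copy gives a factor of modulus at most $\prod_j(1+4\theta^2\mu_j^2/k^2)^{-1/4}$, where the $\mu_j$ are the eigenvalues of $\Sigma^{1/2}B\Sigma^{1/2}$.

### A.2. Bounds for characteristic functions

A *site* is an interval of $L$ consecutive indices, where $L$ is a constant fixed below. We consider sets $I$ of sites whose $2m$-neighbourhoods are disjoint and contained in $[1,n]$. Let $\mathcal F_I$ be generated by the innovations outside these sites.

Obtain $\eta'$ from $\eta$ by resampling the innovations in the sites, and let $W_t'$ be the corresponding sequence. For $i\in I$ put $x_i=\frac12\sum_t(W_t-W_t')$, summing over the $t$ within distance $m$ of site $i$. The $x_i$ are i.i.d. and $O(1)$.

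Take independent fair signs $\sigma_i$, and exchange the contents of site $i$ between $\eta$ and $\eta'$ when $\sigma_i=-1$. This preserves the law of $(\eta,\eta')$ given $\mathcal F_I$. Each $W_t$ involves at most one site, so the sums $\sum_{t=1}^nW_t$ and $\sum_{t=1}^nW_t'$ become

$$
A+\Delta\quad\text{and}\quad A-\Delta,\qquad\text{where}\quad A=\tfrac12\sum_{t=1}^n(W_t+W_t'),\quad \Delta=\sum_{i\in I}\sigma_ix_i. \tag{A.6}
$$

**Choice of $L$.** As $n\to\infty$, $x_i$ converges in law to $x=\frac12\sum_{t\in\mathbb Z}(W_t-W_t')$, computed from the original process with a single site $J$ resampled. Let $W^*$ be an independent copy of $W$ whose innovations agree with $\eta'$ on $J$. By (A.1), the variable $2x-\sum_{t\in J}(W_t-W_t^*)$ is bounded in $L^2$ uniformly in $L$. Hence $2\,\mathrm{Cov}(x)/L\to\Sigma$ as $L\to\infty$.

Rank is lower semicontinuous, so we can fix $L$ such that the form $\langle B\cdot,\cdot\rangle$ has rank at least $r$ on the span of the support of $x$. A symmetric matrix has a nonsingular principal submatrix whose size equals its rank. There are therefore support points $z_1,\dots,z_d$, with $d\ge r$, such that $(\langle Bz_a,z_b\rangle)_{a,b}$ is invertible.

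Choose $\varrho>0$ so small that the balls of radius $\varrho$ around the $z_a$ are disjoint and the matrices $(\langle B'y_a,y_b'\rangle)_{a,b}$ have uniformly bounded inverses whenever $\|B'-B\|$, $\|y_a-z_a\|$ and $\|y_b'-z_b\|$ are at most $\varrho$.

A *frame* consists of $d$ indices $i$ whose vectors $x_i$ lie one in each ball. The family $(x_i)$ is *$N$-rich* if it contains at least $N$ disjoint frames. Each ball has probability bounded away from zero for large $n$. Thus $(x_i)_{i\in I}$ is $c|I|$-rich outside an event of probability at most $Ce^{-c|I|}$.

Put $M_N(\gamma)=|\gamma|+1/(N|\gamma|)$. We use Bonami's inequality: the $L^p$ norm of a polynomial of bounded degree in fair signs, with real or Hilbert space coefficients, is at most a constant times its $L^2$ norm (O'Donnell, 2014, Ch. 9).

**Lemma 3.** *Let $(x_i)$ be a fixed $N$-rich family, let $\Delta=\sum\sigma_ix_i$, and let $B'$ be self-adjoint with $\|B'-B\|\le\varrho$. Let $\mathcal L$ and $R$ be real polynomials in the signs, of degrees at most $1$ and $8$. For every integer $k\ge1$,*

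$$
\big|\mathbb E\exp\{\mathrm i(\mathcal L+\gamma\langle B'\Delta,\Delta\rangle+R)\}\big|\le C_k\big(M_N(\gamma)^{d/4}+\|R\|_2^k\big).
$$

*Proof.* First let $R=0$. We may assume that $1/N\le|\gamma|\le c$ for a small $c$, since otherwise the bound is trivial. Choose disjoint index sets $J_1$ and $J_2$ consisting of $N_1=\lfloor c/|\gamma|\rfloor$ and $N_2=\lfloor\min(N/2,\gamma^{-2})\rfloor$ frames, and condition on all other signs.

Let $\tilde\Delta=\sum_{j\in J_1}(\sigma_j-\sigma_j')x_j$, with new independent signs $\sigma_j'$. Apply the Cauchy–Schwarz inequality in the signs of $J_2$, expand the square and integrate those signs out. This bounds the squared modulus of the expectation by

$$
\mathbb E\prod_{i\in J_2}|\cos(2\gamma\langle B'x_i,\tilde\Delta\rangle)|.
$$

All arguments $y$ of the cosine are at most $1$ in modulus when $c$ is small, so $|\cos y|\le e^{-y^2/2}$. By Hölder's inequality over the frames of $J_2$, the display is at most the largest value of $\mathbb E\exp(-2N_2\gamma^2|\xi|^2)$, where $\xi\in\mathbb R^d$ has coordinates $\langle B'x_i,\tilde\Delta\rangle$ with $i$ in one frame.

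By the choice of $\varrho$, $|\mathbb Ee^{\mathrm i\langle y,\xi\rangle}|\le e^{-cN_1|y|^2}$ for $|y|\le c$. Esseen's (1966) concentration inequality bounds the probability of any unit cube by $C\int_{|y|\le c}|\mathbb Ee^{\mathrm i\langle y,\xi\rangle}|\,dy\le CN_1^{-d/2}$. Summing over cubes and using $N_2\gamma^2\le1$, we get

$$
\mathbb E\exp(-2N_2\gamma^2|\xi|^2)\le C(N_1N_2\gamma^2)^{-d/2}\le CM_N(\gamma)^{d/2}.
$$

For general $R$ we may assume $\|R\|_2\le1$ and $N\ge8k$. Replace $e^{\mathrm iR}$ by $P=\sum_{j<k}(\mathrm iR)^j/j!$. By Bonami's inequality this costs $C_k\|R\|_2^k$, and $\|P\|_2\le C_k$.

Partition the indices into $8k$ groups, each $\lfloor N/(8k)\rfloor$-rich. Every multilinear monomial of $P$ omits some group. Hence $P$ is an orthogonal sum $\sum_gP_g$, where $P_g$ does not involve group $g$. For the term $P_g$, condition on the signs outside group $g$ and apply the case $R=0$. ∎

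In the next lemma, $\zeta$ denotes either $S$ or, under (C3), the pair $(S,\Xi)$, where

$$
\Xi=(n\ell)^{-1/2}\sum_{s,t=1}^n\rho_n(s-t)\{\Lambda(W_s,W_t)-\mathbb E\Lambda(W_s,W_t)\} \tag{A.7}
$$

and $\Lambda$ is as in (A.3). In both cases $\zeta=O(1)$.

**Lemma 4.** *Let $T=Q(S)+n^{-1/4}P(\zeta)$, where $P$ is a real polynomial of degree at most four with coefficients bounded in $n$. Then $|\mathbb Ee^{\mathrm i\theta T}|\le Cn^{-3}$ for $n^\epsilon\le|\theta|\le2n^{0.99}$.*

*Proof.* Take $N=\lceil n^{1+\epsilon/2}/|\theta|\rceil$ sites at mutual distances at least $n/(2N)$. This is possible because $m=o(n/N)$. After the exchange leading to (A.6), we have $\zeta=\zeta^{(0)}+\zeta^{(1)}+\zeta^{(2)}$, where $\zeta^{(j)}$ is multilinear and homogeneous of degree $j$ in the signs.

Clearly $\zeta^{(0)}=O(1)$. Resampling one site changes $\zeta$ by $O(n^{-1/2})$, so $\zeta^{(1)}=O(\sqrt{N/n})$. The coefficients of $\zeta^{(2)}$ are $O((n\ell)^{-1/2})$ and vanish unless the two sites are within distance $3\ell$. There are $O(N^2\ell/n)$ such pairs, so $\zeta^{(2)}=O(N/n)$.

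It follows that $\theta T=\mathcal L+(\theta/n)\langle B\Delta,\Delta\rangle+R$, where $\mathcal L$ is affine in the signs and

$$
R=\theta n^{-1/4}\{P(\zeta)-P(\zeta^{(0)})-DP(\zeta^{(0)})[\zeta^{(1)}]\}=O(n^{-1/4+\epsilon/2}).
$$

Outside an event of probability $O(n^{-3})$, the family $(x_i)$ is $cN$-rich and the $L^2$ norm of $R$ over the signs is at most $n^{-1/8}$. Also $M_N(\theta/n)\le3n^{-\epsilon/2}$. Lemma 3 with $k=24$ gives the result when $r\ge24/\epsilon$. ∎

Let $P_3$ and $P_4$ be the cubic and quartic Taylor terms of $\Psi$ at $0$, and set

$$
\Upsilon(z)=Q(z)+n^{-1}P_3(z)+n^{-2}P_4(z),\qquad \Upsilon_n=\Upsilon\Big(\sum_{t=1}^nW_t\Big),\qquad \psi_I(u)=\mathbb E[e^{\mathrm iu\Upsilon_n}\mid\mathcal F_I].
$$

The following is a conditional version of the multiplicative inequality of Bentkus and Götze (1997).

**Lemma 5.** *Let $n^{0.02}\le|I|\le2n^{0.6}$. Outside an $\mathcal F_I$-measurable event of probability $O(n^{-5})$,*

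$$
|\psi_I(u)\psi_I(u')|\le C\big(M_{|I|}(u-u')^{d/4}+n^{-5}\big)\qquad\text{for all }u,u'\in[-3,3].
$$

*Proof.* By (A.6),

$$
\psi_I(u)\overline{\psi_I(u')}=\mathbb E[\exp\{\mathrm iu\Upsilon(A+\Delta)-\mathrm iu'\Upsilon(A-\Delta)\}\mid\mathcal F_I].
$$

Let $E$ be the event that $(x_i)$ is $c|I|$-rich, $\|A\|\le n^{0.6}$ and $\sum_i\|x_i\|^2\le n^{0.62}$. It does not involve the signs, $u$ or $u'$, and $\mathbb P(E^c)=O(n^{-10})$. Thus $\mathbb P(E^c\mid\mathcal F_I)\le n^{-5}$ outside an event of probability $O(n^{-5})$.

On $E$, Taylor expansion at $A$ writes the phase as $\mathcal L+(u-u')\langle B'\Delta,\Delta\rangle+R$. Here $B'=\frac12D^2\Upsilon(A)=B+O(n^{-0.4})$ and $|R|\le C(\|\Delta\|^3/n+\|\Delta\|^4/n^2)$. The $L^2$ norm of $R$ over the signs is therefore at most $Cn^{-0.07}$. Apply Lemma 3 with $k=72$. ∎

### A.3. Proof of Theorem 1

Let $T=\Upsilon_n/n=Q(S)+n^{-1/2}P_3(S)+n^{-1}P_4(S)$. By Taylor's theorem, $|n\Psi(\bar W)-T|\le1/n$ outside an event of probability $O(n^{-2})$. Since $f$ is bounded, it suffices to prove the theorem for $T$.

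**Step 1: low and intermediate frequencies.** Put $\phi_0=e^{\mathrm i\theta Q}$, $\phi_1=\mathrm i\theta P_3\phi_0$ and $\phi_2=(\mathrm i\theta P_4-\theta^2P_3^2/2)\phi_0$. For $|\theta|\le n^\epsilon$,

$$
\mathbb Ee^{\mathrm i\theta T}=\mathbb E(\phi_0+n^{-1/2}\phi_1+n^{-1}\phi_2)(S)+|\theta|n^{-3/2+O(\epsilon)}.
$$

Apply Lemma 2 to each term. The contributions of order $n^{-1/2}$ vanish, because $\mathbb ED^3\phi_0(G)=0$ and $\mathbb E\phi_1(G)=0$ by parity. Bounding the others by (A.5), we obtain

$$
|\mathbb Ee^{\mathrm i\theta T}-\psi(\theta)|\le C|\theta|\big(n^{-1}(1+|\theta|)^{-2}+n^{-3/2+O(\epsilon)}\big).
$$

Together with Lemma 4 and (A.5), this gives

$$
\int_{|\theta|\le2n^{0.99}}\frac{|\mathbb Ee^{\mathrm i\theta T}-\psi(\theta)|}{|\theta|}\,d\theta\le\frac Cn. \tag{A.8}
$$

Esseen's smoothing inequality (Feller, 1971, XVI.3) now yields $\sup_x|\mathbb P(T\le x)-F(x)|\le Cn^{-0.99}$.

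Set $w=n^{-0.55}$ and $H(y)=w(1+w|y|)^{-2}$. By the last bound, $\Upsilon_n$ falls in any given interval of length $1/w$ with probability at most $C/(nw)$. Hence

$$
\sup_x\mathbb EH(\Upsilon_n-x)\le C/n. \tag{A.9}
$$

**Step 2: splitting the remaining frequencies.** Let $K$ be a probability density whose Fourier transform $\hat K$ is smooth and supported in $[-1,1]$. Put $\delta_n(x)=\mathbb P(\Upsilon_n\le x)-F(x/n)$. Then

$$
\sup|\delta_n|\le2\sup|\delta_n*K|+C/n.
$$

Indeed, $\delta_n(x+y)\ge\delta_n(x)-Cy/n$ for $y\ge0$, and $K$ gives mass at least $3/4$ to a fixed interval. Moreover,

$$
(\delta_n*K)(x)=\frac1{2\pi}\int e^{-\mathrm iux}\,\frac{\mathbb Ee^{\mathrm iu\Upsilon_n}-\psi(nu)}{-\mathrm iu}\,\hat K(u)\,du .
$$

Choose a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi(\cdot-j)=1$. Let $u_j=jw$ and $\mathcal J=\{j:n^{-0.01}\le|u_j|\le2\}$. Insert the partition $\chi(u/w-j)$ into the integral. The indices outside $\mathcal J$ contribute $O(1/n)$ by (A.8). For the indices in $\mathcal J$, the term $\psi(nu)$ contributes $O(1/n)$ by (A.5).

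It remains to prove that, uniformly in $x$,

$$
\Big|\sum_{j\in\mathcal J}\mathbb E\big[e^{\mathrm iu_j(\Upsilon_n-x)}k_j(\Upsilon_n-x)\big]\Big|\le\frac Cn, \tag{A.10}
$$

where

$$
k_j(y)=\int e^{\mathrm ivy}\chi(v/w)\frac{\hat K(u_j+v)}{u_j+v}\,dv.
$$

Integration by parts gives

$$
|k_j(y)|\le CH(y)/|u_j|,\qquad |k_j'(y)|\le CwH(y)/|u_j|. \tag{A.11}
$$

In particular, $\sum_{j\in\mathcal J}\sup|k_j|\le C\log n$. Events of probability $O(n^{-2})$ may therefore be discarded.

**Step 3: the large scale.** Take sets of sites $I_2\subset I_1$ with $|I_1|=\lceil n^{0.6}\rceil$ and $|I_2|=\lceil n^{0.02}\rceil$, so that $\mathcal F_{I_1}\subset\mathcal F_{I_2}$. Define the $\mathcal F_{I_1}$-measurable set

$$
\mathcal A=\Big\{j\in\mathcal J:\sup_{|u-u_j|\le w}|\psi_{I_1}(u)|>n^{-2}\Big\}.
$$

Conditioning on $\mathcal F_{I_1}$ shows that the indices outside $\mathcal A$ contribute $O(n^{-2}\log n)$ to (A.10).

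Let $j,j'\in\mathcal A$ with $|j-j'|\ge3$. Choose $u$ and $u'$ in the corresponding intervals at which $|\psi_{I_1}|>n^{-2}$. Then $|u-u'|\ge w$, and outside its exceptional event Lemma 5 gives

$$
n^{-4}\le C(|u-u'|+n^{-0.05})^{d/4}+Cn^{-5}.
$$

For $r\ge2000$ this forces $|u_j-u_{j'}|\ge n^{-0.01}$. So within each residue class of $j$ modulo $3$, the points $u_j$ with $j\in\mathcal A$ are $n^{-0.01}$-separated. In particular, $|\mathcal A|\le Cn^{0.01}$.

**Step 4: the small scale.** We claim that, outside the exceptional events,

$$
\sum_{j\in\mathcal A}\frac{|\psi_{I_2}(u_j)|}{|u_j|}\le C. \tag{A.12}
$$

Fix a residue class. For $|\gamma|\ge n^{-0.01}$ we have $M_{|I_2|}(\gamma)\le2|\gamma|$. Apply Lemma 5 first with $u'=0$ and then to two distinct points of the class. This gives

$$
|\psi_{I_2}(u_j)|\le C|u_j|^8,\qquad |\psi_{I_2}(u_j)\psi_{I_2}(u_{j'})|\le C|u_j-u_{j'}|^8 .
$$

Order the points by decreasing $|\psi_{I_2}|$. Among the first $k\ge2$ of them, two lie within distance $4/(k-1)$. Hence the $k$th value is at most $Ck^{-4}$. Since $|\psi_{I_2}(u_j)|/|u_j|\le C|\psi_{I_2}(u_j)|^{7/8}$, the class contributes at most $C\sum_kk^{-7/2}$. This proves (A.12).

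**Step 5: combining the scales.** Let $\Upsilon_n^\circ=\mathbb E[\Upsilon_n\mid\mathcal F_{I_2}]$. Resampling the sites in $I_2$ changes $\sum_tW_t$ by $O(n^{0.01})$, and hence changes $\Upsilon_n$ by $O(n^{0.51})$. Therefore $w|\Upsilon_n-\Upsilon_n^\circ|\le n^{-0.03}$ outside an event of probability $O(n^{-2})$. It follows that (A.9) also holds for $\Upsilon_n^\circ$.

By (A.11) and Step 3, outside the exceptional events,

$$
\sum_{j\in\mathcal A}|k_j(\Upsilon_n-x)-k_j(\Upsilon_n^\circ-x)|\le Cn^{0.01}\,n^{0.01}\,n^{-0.03}H(\Upsilon_n^\circ-x).
$$

For $j\in\mathcal A$ we may thus replace $k_j(\Upsilon_n-x)$ by $k_j(\Upsilon_n^\circ-x)$ in (A.10), at a total cost $O(1/n)$. Both $\mathcal A$ and $\Upsilon_n^\circ$ are $\mathcal F_{I_2}$-measurable. Conditioning on $\mathcal F_{I_2}$ bounds the resulting sum by

$$
C\,\mathbb E\Big[H(\Upsilon_n^\circ-x)\sum_{j\in\mathcal A}\frac{|\psi_{I_2}(u_j)|}{|u_j|}\Big].
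$$

This is $O(1/n)$ by (A.12) and (A.9). Hence (A.10) holds, and the theorem follows. ∎

### A.4. Proofs of Theorems 2 and 3 and Proposition 1

*Proof of Theorem 2.* Put $b=\ell/n$, $b_1=n^{-1}\sum_k\rho_n(k)=c_1b+o(b)$ and $a_n=b+\ell^{-2}$. Let $S_Z$ and $G_Z$ be the first components of $S$ and $G$, and write $z\odot z'=(z\otimes z'+z'\otimes z)/2$.

**Step 1: smoothness of the quantile.** Complete the self-adjoint trace class operators in the Hilbert norm $(\|E\|_{HS}^2+(\operatorname{tr}E)^2)^{1/2}$. The completion $\mathcal K$ consists of pairs formed by a self-adjoint Hilbert–Schmidt operator and a real number, which we still call its trace.

For $E\in\mathcal K$, let $F(x;E)$ and $\psi(\theta;E)$ be the distribution function and characteristic function of $\operatorname{tr}E+\sum_j\lambda_j(E)(g_j^2-1)$. With $\mathcal R=(I-2\mathrm i\theta E)^{-1}$, the derivatives in $E$ are

$$
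D\psi[E']=\mathrm i\theta\operatorname{tr}(\mathcal RE')\,\psi,\qquad
D^2\psi[E',E']=-\theta^2\{(\operatorname{tr}\mathcal RE')^2+2\operatorname{tr}(\mathcal RE'\mathcal RE')\}\,\psi . \tag{A.13}
$$

Here $\operatorname{tr}(\mathcal RE')=\operatorname{tr}E'+\operatorname{tr}((\mathcal R-I)E')$, $\|\mathcal R\|\le1$ and $\|\mathcal R-I\|_{HS}\le2|\theta|\|E\|_{HS}$. Higher derivatives are likewise bounded by $|\psi|$ times a polynomial in $|\theta|$.

For $E$ near $\Gamma$ we have $|\psi(\theta;E)|\le C(1+|\theta|)^{-r/2}$. By Fourier inversion, $F(x;E)$ has four bounded derivatives there. Since $f(q)>0$, the quantile $q(E)$ has three bounded derivatives near $\Gamma$. Write $q'$ and $q''$ for its derivatives at $\Gamma$.

By (A.13), $DF[E']=-\sum_j\langle E'e_j,e_j\rangle f_j$ at $\Gamma$ for trace class $E'$. Thus $q'(E')=\operatorname{tr}(\Omega E')$, where $\Omega e_j=(f_j(q)/f(q))e_j$. Homogeneity gives $\operatorname{tr}(\Omega\Gamma)=q$.

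**Step 2: stochastic expansion.** The multipliers are Gaussian, so $Q_n^*=q(\hat\Gamma)$ with $\hat\Gamma=n^{-1}\sum_{s,t}\rho_n(s-t)\check Z_s\odot\check Z_t$. Moreover,

$$
\check Z_t=Z_t-\bar Z-\bar U\otimes(V_t-\bar V)-(U_t-\bar U)\otimes\bar V. \tag{A.14}
$$

Define $\Xi\in\mathcal K$ by (A.7) with $\Lambda(W_s,W_t)=Z_s\odot Z_t$. By (C3) and dominated convergence,

$$
\bar\Gamma:=\frac1n\sum_{s,t}\rho_n(s-t)\mathbb E[Z_s\odot Z_t]=\Gamma-c_0\ell^{-2}\Gamma^{(2)}+o(\ell^{-2})+O(1/n).
$$

The row sums $\sum_t\rho_n(s-t)$ equal $nb_1$, except for $O(\ell)$ values of $s$ near the ends of the sample. By (A.2), subtracting $\bar Z$ in (A.14) therefore contributes $-b_1S_Z\otimes S_Z+O(b^{3/2})$ to $\hat\Gamma$.

The last two terms of (A.14) contribute $n^{-1/2}\mathcal L(S)+O(n^{-1/2}(\sqrt b+\ell^{-2}))$, where $\mathcal L$ is a fixed bounded linear map. For the Hilbert–Schmidt component, this follows from (A.3) applied to $W_s\otimes W_t$. The trace of the cross term is $n^{-1/2}$ times the inner product of $S$ with another sum covered by (A.3). The square of the two terms contributes a nonnegative operator with trace $O(1/n)$.

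Since $n^{1/6}\le\ell\le n^{1/2}$, we obtain

$$
\hat\Gamma=\bar\Gamma+\sqrt b\,\Xi+n^{-1/2}\mathcal L(S)-b_1S_Z\otimes S_Z+O(a_nn^{-1/12}).
$$

Expand $q(\hat\Gamma)$ to second order. Outside an event of probability $O(n^{-2})$, and up to an error of modulus at most $a_nn^{-1/24}$,

$$
n\,\mathrm{HSIC}_n-Q_n^*=T^\circ-q-q'(\bar\Gamma-\Gamma), \tag{A.15}
$$

where, for a fixed odd polynomial $P$,

$$
T^\circ=Q(S)+n^{-1/2}P(S)-\sqrt b\,q'(\Xi)+b_1\langle\Omega S_Z,S_Z\rangle-\tfrac b2q''(\Xi,\Xi).
$$

**Step 3: the characteristic function of $T^\circ$.** Let $|\theta|\le n^\epsilon$ and $\phi_0=e^{\mathrm i\theta Q}$, viewed as a function of the first component. Expand $e^{\mathrm i\theta(T^\circ-Q(S))}$ to second order. The only second-order term that matters is $-\theta^2bq'(\Xi)^2/2$; the others, together with the remainder, contribute $|\theta|bn^{-1/12+O(\epsilon)}$.

As in the proof of Theorem 1,

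$$
\mathbb E[(1+\mathrm i\theta n^{-1/2}P(S))\phi_0(S)]=\psi(\theta)+|\theta|n^{-1+O(\epsilon)}.
$$

For the terms involving $\Xi$, summability of the third cumulants gives $\mathrm{cum}(\Xi,S)=O(\ell^{-1/2})$. For a symmetric bilinear form $\Lambda$, decomposing fourth moments into pairings and a fourth cumulant gives

$$
\sqrt b\,\mathrm{cum}(q'(\Xi),S_Z,S_Z)[\Lambda]=2b_1\operatorname{tr}(\Gamma\Omega\Gamma\Lambda)+O(\|\Lambda\|/n).
$$

The error collects the fourth cumulants and the edge effects, which are $O(b^2)=O(1/n)$. Also, $\|\mathbb ED\phi_0(S)\|\le n^{-1/2+O(\epsilon)}$ by Lemma 2 and parity.

Apply Lemma 1 to $(S,\Xi)$ with blocks of length $\lceil\ell\rceil$, which (A.2) and (A.3) permit. The case $k=2$, followed by Lemma 2, gives

$$
\sqrt b\,\mathbb E[q'(\Xi)\phi_0(S)]=b_1\operatorname{tr}(\Gamma\Omega\Gamma\,\mathbb ED^2\phi_0(G))+bn^{-1/12+O(\epsilon)}.
$$

The case $k=1$ gives, for any bounded bilinear form $\Lambda$ on $\mathcal K$,

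$$
\mathbb E[\Lambda(\Xi,\Xi)\phi_0(S)]=\psi(\theta)\,\mathbb E\Lambda(\Xi,\Xi)+n^{-1/12+O(\epsilon)}.
$$

Finally, Lemma 2 and Gaussian integration by parts give

$$
\mathbb E[\langle\Omega S_Z,S_Z\rangle\phi_0(S)]=q\psi(\theta)+\operatorname{tr}(\Gamma\Omega\Gamma\,\mathbb ED^2\phi_0(G))+n^{-1/2+O(\epsilon)}.
$$

The two trace terms cancel. With $\mu_n=-b_1q+\frac b2\mathbb Eq''(\Xi,\Xi)$ and $v_n=b\,\mathbb E[q'(\Xi)^2]$, we obtain

$$
\mathbb Ee^{\mathrm i\theta T^\circ}=\psi(\theta)(1-\mathrm i\theta\mu_n-\theta^2v_n/2)+|\theta|bn^{-1/12+O(\epsilon)}.
$$

Lemma 4 applies to $T^\circ$, because $\sqrt b\le n^{-1/4}$. Since $n^{-0.99}=o(b)$, Esseen's smoothing inequality with cut-off $n^{0.99}$ gives

$$
\sup_x|\mathbb P(T^\circ\le x)-F(x)-\mu_nf(x)-v_nf'(x)/2|=o(b). \tag{A.16}
$$

By (A.15), the rejection probability is therefore

$$
\alpha+\kappa_1\ell^{-2}-\mu_nf(q)-v_nf'(q)/2+o(a_n). \tag{A.17}
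$$

**Step 4: the constant $\kappa_2$.** We have $|\rho_n(k+h)-\rho_n(k)|^2\le2(1-\rho_n(h))$, so $\ell^{-1}\sum_k\rho_n(k)\rho_n(k+h)\to c_2$ for each $h$.

Decompose $\mathbb E\Lambda(\Xi,\Xi)$ into pairings and fourth cumulants. The cumulants contribute $O(1/\ell)$. Dominated convergence and Isserlis' formula give

$$
\mathbb E\Lambda(\Xi,\Xi)\to c_2\,\mathbb E\Lambda(E,E),\qquad\text{where }E=G_Z\otimes G_Z-\Gamma.
$$

Differentiating the identity $F(q(\cdot);\cdot)=1-\alpha$ twice gives

$$
-fq''(E,E)-f'q'(E)^2=D^2F[E,E]+2Df[E]\,q'(E).
$$

For this random $E$, and with $\mathcal R$ evaluated at $\Gamma$,

$$
\mathbb E(\operatorname{tr}\mathcal RE)^2=2\operatorname{tr}((\mathcal R\Gamma)^2),\qquad
\mathbb E\operatorname{tr}(\mathcal RE\mathcal RE)=(\operatorname{tr}\mathcal R\Gamma)^2+\operatorname{tr}((\mathcal R\Gamma)^2).
$$

By (A.13) and $F(x;\tau\Gamma)=F(x/\tau)$, it follows that

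$$
\mathbb ED^2F[E,E]=2D^2F[\Gamma,\Gamma]=2(2qf+q^2f').
$$

The diagonal entries of $E$ are the independent variables $\lambda_j(g_j^2-1)$, so $\mathbb E[Df[E]\,q'(E)]=-2\sum_j\lambda_j^2f_jf_j'/f$. Hence $-\mu_nf-v_nf'/2=\kappa_2b+o(b)$. Substituting this in (A.17) completes the proof. ∎

*Proof of Theorem 3.* Let $|k|\le n^{1/40}$. By Burkholder's inequality and (A.14), the symmetric part of $\hat\Gamma_k-\Gamma_k$ is $O(n^{-1/2})$ in $\mathcal K$. The omitted lags are negligible by (A.1). Both pilot estimates therefore have error $O(n^{3/40-1/2})=O(n^{-0.425})$.

The constants in (2) are locally Lipschitz functions of $(\Gamma,\Gamma^{(2)})\in\mathcal K^2$. For $\kappa_1=-c_0DF[\Gamma^{(2)}]$ and for $q$, $f$ and $f'$, this follows from Step 1 above. The remaining sum is

$$
\sum_j\lambda_j^2f_jf_j'=\operatorname{tr}(\Gamma\Omega_0\Gamma\Omega_1),\qquad
\Omega_k=\frac1{2\pi}\int(-\mathrm i\theta)^ke^{-\mathrm i\theta q}\,\psi\,\mathcal R\,d\theta,
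$$

and $\Omega_0,\Omega_1$ are locally Lipschitz in operator norm. Consequently, $|\hat\ell/\ell^*-1|\le n^{-0.4}$ outside an event of probability $O(n^{-2})$.

Regard $\hat\Gamma$ as a function of $\ell$. Then $\ell\,\partial_\ell\hat\Gamma$ is the same estimator with the window $-x\rho'(x)=O(x^2)$. By (A.3) and (A.14), it is $O(\sqrt b+\ell^{-2})$, which is $O(n^{-1/3})$ for $\ell\asymp n^{1/3}$.

Integrate $\|\partial_\ell\hat\Gamma\|$ over the deterministic interval $|\ell/\ell^*-1|\le n^{-0.4}$. It follows that the critical values at $\hat\ell$ and $\ell^*$ differ by at most $n^{-0.7}$ outside an event of probability $O(n^{-2})$. By (A.15) and (A.16), the two rejection probabilities differ by $o(n^{-2/3})$. Both assertions now follow from Theorem 2 by minimizing $|\kappa_1\ell^{-2}+\kappa_2\ell/n|$. ∎

*Proof of Proposition 1.* The constant $\kappa_2$ is scale invariant, so we may take $\sum_j\lambda_j^2=1/2$. Then $\max_j\lambda_j\to0$ and $\tau=\sum_j\lambda_j\to\infty$, and $Q(G)-\tau$ is asymptotically standard normal.

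Once $\max_j\lambda_j^2\le1/32$, concavity of the logarithm gives $|\psi(\theta)|\le(1+\theta^2/8)^{-4}$. By Fourier inversion, $q=\tau+z_\alpha+o(1)$, $f(q)\to\varphi(z_\alpha)$ and $f'(q)\to-z_\alpha\varphi(z_\alpha)$, while the $f_j$ and $f_j'$ are uniformly bounded. The term $c_2q^2f'$ therefore dominates in (2), which proves the result. ∎
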